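\documentclass[a4paper]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\bir}{\mathrm{bir}}
\DeclareMathOperator{\cg}{cov.gon}
\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\GL}{GL}

\title{Covering gonality of Drinfeld quotients is linear in the volume}
\author{Claude}
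\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the covering gonality of a quotient of the $n$-dimensional Drinfeld space is at least a constant times its volume, provided that the residue field is large in terms of $n$. This extends the linear gonality bounds for modular curves to towers of compact ball quotients and of Drinfeld modular varieties in every dimension. The order of growth is optimal.

The proof uses higher-dimensional brambles. The same argument gives multiplicative bounds for very general complete intersections of arbitrary degrees, and shows that Ramanujan complexes of large thickness have the topological overlap property in their top dimension.
\end{abstract}

\section{Introduction and notation}
Let $X$ be an algebraic variety of dimension $n$. The \emph{covering gonality} $\cg(X)$ is the least $k$ such that a general point of $X$ lies on a curve of gonality $k$. The \emph{degree of irrationality} $\irr(X)$ is the least degree of a dominant rational map $X\dashrightarrow\PP^n$; see \cite{BDELU,CM} for both notions. If $X\to X_0$ is a finite cover of degree $N$, then
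\begin{equation}\label{upper}
\cg(X)\leq\irr(X)\leq N\cdot\irr(X_0).
\end{equation}
For $n=1$ this has the right order of magnitude in arithmetic towers. That was shown by Abramovich \cite{Abr} for modular curves, and by Cornelissen, Kato and Kool \cite{CKK} for Drinfeld modular curves. We consider the problem of finding such a linear lower bound for modular varieties of higher dimension.

Our main result solves this problem for varieties uniformized by the Drinfeld space $\Omega$ over a local field $F$ with large residue field. For a lattice $\Gamma\subset\PGL_{n+1}(F)$ we prove
\[
\cg(\Gamma\backslash\Omega)\geq c_n\vol(\Gamma),
\]
where $c_n>0$ depends on $n$ only. Results of Hwang and To \cite{HT}, Bakker and Tsimerman \cite{BT} and Brunebarbe \cite{Bru} show that the gonality of curves tends to infinity in various towers of locally symmetric varieties. They are not restricted to curves through a general point, but they do not give bounds linear in $N$. We know of no earlier tower of \'etale covers of dimension $n\geq 2$ in which the covering gonality was shown to grow linearly.

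The idea comes from the theorem of van Dobben de Bruyn and Gijswijt \cite{DG} that the gonality of a graph is at least its treewidth. They follow a divisor as it sweeps through the graph, and show that it needs many chips to get past a bramble. We follow a family of pencils as it sweeps through an $n$-dimensional complex of valuations, and show that one of its divisors meets every member of a suitable higher bramble. We then construct large brambles in quotients of buildings.

The rest of this section collects what we need on valuations, complexes, buildings and brambles. The main theorem is proved in Section 2 and applied to ball quotients and Drinfeld modular varieties in Section 3. Section 4 treats complete intersections, and Section 5 treats topological overlap.

\subsection{Varieties and valuations}
Throughout, $n\geq2$, and $\K$ is an algebraically closed field that is complete for a nontrivial non-archimedean absolute value. Varieties are integral. Cohomology is sheaf cohomology, with real coefficients unless a sheaf is specified.

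We use covering gonality in the following form. If $X$ is an $n$-dimensional variety over $\K$ and $k=\cg(X)$, then there are a finite extension $L_0$ of $\K(X)$, a projective variety $S$ of dimension $n-1$, and an inclusion of $\K$-algebras
\begin{equation}\label{family}
\K(S\times\PP^1)\subseteq L_0\quad\text{of degree at most $k$.}
\end{equation}
Indeed, take a covering family of $k$-gonal curves, cut its base down to dimension $n-1$, and pass to a finite cover of the base over which the pencil is defined (cf.\ \cite[\S1]{BDELU}). No separability is assumed.

We write $X^\an$ for the Berkovich analytification of $X$. Its subspace $X^\bir$ of points over the generic point is the set of absolute values on $\K(X)$ extending that of $\K$, with the topology of pointwise convergence. We need three standard facts; for the first two, see \cite[Chapters 3, 4 and 6]{Ber90}.
\begin{itemize}
\item[(B1)] If $W$ is a projective variety over a complete non-archimedean field, then $W^\an$ is compact Hausdorff of covering dimension at most $\dim W$. Hence all sheaves on $W^\an$ have vanishing cohomology in degrees above $\dim W$.
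\item[(B2)] Over any such field, $(\PP^1)^\an$ is contractible.
\item[(B3)] For $x\in X^\an$, let $d(x)$ be the residual transcendence degree plus the rational rank of the value group of the valued field $\mathcal H(x)$, both taken relative to $\K$. If $d(x)=n$, then $x\in X^\bir$. This follows from Abhyankar's inequality.
\end{itemize}

Call a compact Hausdorff space $Y$ \emph{$n$-Leray} if $H^j(A)=0$ for all closed $A\subseteq Y$ and all $j\geq n$. This holds if $Y$ is contractible of covering dimension at most $n$, because $H^j(Y)\to H^j(A)$ is then surjective for $j\geq n$.

\begin{lemma}\label{leray}
If $S$ is a projective variety of dimension $n-1$, then $(S\times\PP^1)^\an$ is $n$-Leray.
\end{lemma}
\begin{proof}
Let $A$ be a closed subset and $p\colon A\to S^\an$ the projection. The fibre over $s$ is a closed subset of the analytic projective line over $\mathcal H(s)$, which is $1$-Leray by (B1) and (B2). By proper base change, the higher direct images of the constant sheaf under $p$ vanish. So $H^j(A)=H^j(S^\an,p_*\R)$, which is zero for $j\geq n$ by (B1).
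\end{proof}

\subsection{Coloured complexes}
Put $I:=\{0,\ldots,n\}$. A \emph{coloured complex} $Z$ is a countable, locally finite cell complex obtained from $n$-simplices, called \emph{chambers}, whose vertices are labelled bijectively by $I$, by gluing faces in a label-preserving way. Different faces may have the same vertices. Chambers are closed. We always equip the set of chambers with a probability measure $\mu$ that gives each chamber positive mass.

For $J\subseteq I$, each chamber has one face with label set $J$, its \emph{$J$-face}. Let $V_J\subseteq L^2(\mu)$ be the space of functions that depend only on the $J$-face, so that $V_\emptyset$ consists of the constants. Let $E_J$ be the orthogonal projection onto $V_J$, which is a conditional expectation. We set
\[
M_{J,J'}:=E_JE_{J'}-E_{J\cap J'}=(E_J-E_{J\cap J'})(E_{J'}-E_{J\cap J'}).
\]
Following the terminology of \cite{GLL}, we call $Z$ an \emph{$\varepsilon$-product} if $\|M_{J,J'}\|\leq\varepsilon$ for all $J,J'\subseteq I$.

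The next lemma is a form of Garland's vanishing theorem \cite{Gar}. We include the computation.

\begin{lemma}\label{garland}
If $Z$ is a finite $\varepsilon$-product with $\varepsilon<1/n$, then $\widetilde H^j(Z)=0$ for $0\leq j\leq n-1$.
\end{lemma}
\begin{proof}
The augmented cellular cochain complex is $C^j=\bigoplus_{|J|=j+1}V_J$. Writing $s(i,J):=(-1)^{|\{l\in J:\,l<i\}|}$, the differential and its adjoint are
\[
(d\phi)_J=\sum_{i\in J}s(i,J)\,\phi_{J-i},\qquad (d^*\phi)_J=\sum_{l\notin J}s(l,J+l)\,E_J\phi_{J+l}.
\]
For $i\in J$ and $l\notin J$ we have $s(l,J+l)s(i,J+l)=-s(i,J)s(l,J-i+l)$. Therefore, for $\phi\in C^j$,
\[
((d^*d+dd^*)\phi)_J=(n-j)\phi_J+\sum_{i\in J}E_{J-i}\phi_J+\sum_{i\in J,\ l\notin J}\pm M_{J,J-i+l}\,\phi_{J-i+l}.
\]
The middle sum is positive semidefinite and the last sum has $(j+1)(n-j)$ terms. It follows that
\[
\|d\phi\|^2+\|d^*\phi\|^2\geq(n-j)\bigl(1-(j+1)\varepsilon\bigr)\|\phi\|^2.
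\]
So there are no nonzero harmonic cochains in degrees $0,\ldots,n-1$.
\end{proof}

\subsection{Buildings and Drinfeld quotients}\label{buildings}
Let $F$ be a non-archimedean local field, of any characteristic, whose residue field has $q$ elements. Let $\Delta$ be the Bruhat--Tits building of $\PGL_{n+1}(F)$. It is an $n$-dimensional simplicial complex with vertices labelled by $I$, and it has the following properties (see \cite{AB}).
\begin{itemize}
\item[(i)] Every vertex lies in the same finite number $m$ of chambers.
\item[(ii)] The link of a face of codimension two is $K_{q+1,q+1}$ or the incidence graph of a projective plane of order $q$.
\item[(iii)] For $A\subseteq I$, two chambers with the same $(I\setminus A)$-face are joined by a sequence of chambers in which consecutive members share an $(I-i)$-face for some $i\in A$.
\end{itemize}
A discrete subgroup $\Gamma\subset\PGL_{n+1}(F)$ is a \emph{lattice} if
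\[
\vol(\Gamma):=\sum_{v}\frac1{|\Gamma_v|}<\infty,
\]
where $v$ runs over representatives of the vertex orbits. Passing to a subgroup of index $a$ multiplies the volume by $a$. The elements of $\Gamma$ that preserve labels form a subgroup of finite index.

If $\Gamma$ preserves labels, then $\Gamma\backslash\Delta$ is a coloured complex. We give the orbit of a chamber $c$ mass proportional to $1/|\Gamma_c|$. For $J\neq\emptyset$, the operator $E_J$ then takes a $\Gamma$-invariant function to its plain average over the chambers of $\Delta$ with a given $J$-face.

Estimates like the following are known; compare \cite{DJ,DD}. The proof below uses a device of Fannes, Nachtergaele and Werner \cite{FNW}.

\begin{lemma}\label{product}
Let $\Gamma$ be a label-preserving lattice and let $q\geq4n^2$. Then $\Gamma\backslash\Delta$ is an $\varepsilon$-product for $\varepsilon=16(n+1)^2/\sqrt q$. The chambers containing any given point have total mass at most $(n+1)/\vol(\Gamma)$.
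\end{lemma}
\begin{proof}
Before normalization, the chambers at a vertex $v$ have total mass $m/|\Gamma_v|\leq m$, and all chambers together have mass $m\vol(\Gamma)/(n+1)$. The chambers containing a given point share a vertex, so the second statement follows.

Put $\lambda:=q^{-1/2}$, $P_i:=E_{I-i}$ and $Q_i:=1-P_i$. For $i\neq j$ let $R:=E_{I-i-j}$. The normalized incidence matrices of the graphs in (ii) have second singular value $0$ and $\sqrt q/(q+1)$. Hence $\|P_iP_j-R\|\leq\lambda$, and so $\|P_iP_j-P_jP_i\|\leq2\lambda$. On the kernel of $R$ we get $P_i+P_j\leq1+\lambda$, while $Q_i$ and $Q_j$ vanish on the image of $R$. Thus $(Q_i+Q_j)^2\geq(1-\lambda)(Q_i+Q_j)$, that is,
\[
Q_iQ_j+Q_jQ_i\geq-\lambda(Q_i+Q_j).
\]
For nonempty $A\subseteq I$, the operator $H:=\sum_{i\in A}Q_i$ therefore satisfies $H^2\geq(1-n\lambda)H\geq\frac12H$. Its kernel is $V_{I\setminus A}$ by (iii). So $\|(1-E_{I\setminus A})\phi\|\leq2\|H\phi\|$ for all $\phi$.

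Let $W$ be a product of $\ell$ operators $P_i$ in which exactly the indices $i\in A$ occur. Commuting $Q_i$ up to a factor $P_i$ gives $\|Q_iW\|\leq2\ell\lambda$ for $i\in A$. Since $E_{I\setminus A}W=E_{I\setminus A}$, we obtain
\[
\|W-E_{I\setminus A}\|\leq4(n+1)\ell\lambda.
\]
This is also true for the empty product. Apply it to $W_J:=\prod_{i\notin J}P_i$, to $W_{J'}$ and to $W_JW_{J'}$. The triangle inequality gives $\|M_{J,J'}\|\leq(4+4+8)(n+1)^2\lambda$.
\end{proof}

Now let $\K$ be the completed algebraic closure of $F$. The \emph{Drinfeld space} $\Omega$ is the complement in $(\PP^n_\K)^\an$ of all $F$-rational hyperplanes. A lattice $\Gamma$ acts on it properly discontinuously. A \emph{Drinfeld quotient} is a variety $X_\Gamma$ over $\K$ with $X_\Gamma^\an\cong\Gamma\backslash\Omega$. It exists if $\Gamma$ is torsion-free and cocompact \cite{Mus,Kur}, and for the congruence groups that arise from Drinfeld modules \cite{Dri}.

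A point of $\Delta$ is a homothety class of norms on the $F$-linear forms in $n+1$ variables. Choosing an orthogonal basis $x_0,\ldots,x_n$ and setting $|\sum a_ux^u|:=\max_u|a_u|\prod_i\|x_i\|^{u_i}$ defines a point $x\in\Omega$ with $d(x)=n$. This gives a continuous equivariant injection $\Delta\to\Omega$ \cite{Ber95}. The map $\Omega\to X_\Gamma^\an$ induces finite extensions of the fields $\mathcal H(x)$, so it preserves $d(x)$. By (B3) we obtain a continuous injection
\begin{equation}\label{embedding}
\Gamma\backslash\Delta\longrightarrow X_\Gamma^\bir.
\end{equation}

\subsection{Brambles}
Let $Z$ be a compact Hausdorff space. An \emph{$n$-bramble} in $Z$ is a finite nonempty family $\B$ of nonempty closed subsets such that the union $U$ of any nonempty subfamily satisfies
\[
\widetilde H^j(U)=0\qquad(0\leq j\leq n-1).
\]
For $n=1$ this would say that the members are connected and meet pairwise, which is the strict form of the brambles of Seymour and Thomas \cite{ST}. Two-dimensional brambles, with simple connectivity in place of vanishing cohomology, were used by Eppstein et al.\ \cite{EHMNSW} to study maps to the plane. Real cohomology suits us because of Lemma~\ref{garland}, and because it allows averaging over a Galois group.

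\section{Proof of the main theorem}
We fix the constants
\[
\eta:=\frac1{4n},\qquad\theta:=\frac{\eta}{2^{n+2}},\qquad\varepsilon_n:=\frac{\theta^{n+2}}{2^{2n+3}},\qquad\delta_n:=\frac{\theta^{2n+2}}{2^{n+4}},
\]
and put $c_n:=\delta_n/(n+1)$ and $q_n:=(16(n+1)^2/\varepsilon_n)^2$.

\begin{theorem}\label{main}
Let $F$ be a non-archimedean local field whose residue field has at least $q_n$ elements. Let $\Gamma\subset\PGL_{n+1}(F)$ be a lattice with Drinfeld quotient $X_\Gamma$. Then
\[
\cg(X_\Gamma)\geq c_n\vol(\Gamma).
\]
\end{theorem}

The proof takes four lemmas. The first two show that a covering family of $k$-gonal curves yields $k$ points that hit any given $n$-bramble. The other two construct an $n$-bramble that is hard to hit. We begin with a variant of the topological Helly theorem.

\begin{lemma}\label{helly}
Let a finite group $G$ act on a compact Hausdorff space $T$, with quotient $\pi\colon T\to Z$. Let $f\colon T\to Y$ be a continuous map to an $n$-Leray space, and let $\B$ be an $n$-bramble in $Z$. Then the sets $f(\pi^{-1}(B))$, $B\in\B$, have a common point.
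\end{lemma}
\begin{proof}
Write $\B=\{B_1,\ldots,B_h\}$, and put $T_i:=\pi^{-1}(B_i)$ and $Y_i:=f(T_i)$.

Consider first any compact Hausdorff space $W$ with closed subsets $W_1,\ldots,W_h$. For nonempty $\sigma\subseteq\{1,\ldots,h\}$ let $W_\sigma:=\bigcup_{i\in\sigma}W_i$, and let $\R_{W_\sigma}$ be the direct image on $W$ of the constant sheaf on $W_\sigma$. Define a complex of sheaves in degrees $\leq 0$ by
\[
\mathcal K_W^{-p}:=\bigoplus_{|\sigma|=p+1}\R_{W_\sigma},
\]
the differential being the alternating sum of the restriction maps. It has a spectral sequence
\[
\mathsf E_1^{-p,j}(W)=\bigoplus_{|\sigma|=p+1}H^j(W_\sigma)\ \Longrightarrow\ \mathbb H^{j-p}(W,\mathcal K_W).
\]
No nonzero differential leaves position $(0,0)$. The differential arriving there on page $r$ starts at $(-r,r-1)$. We write $e_W\in\mathsf E_1^{0,0}(W)$ for the constant function $1$ on $W_1$.

Suppose that $\bigcap_iY_i=\emptyset$. The stalk of $\mathcal K_Y$ at $y$ is the chain complex of the simplex on $\{1,\ldots,h\}$ relative to its face $\{i: y\notin Y_i\}$. This face is nonempty, so $\mathcal K_Y$ is exact and $\mathsf E_\infty^{0,0}(Y)=0$. As $Y$ is $n$-Leray, position $(-r,r-1)$ is zero for $r\geq n+1$. Hence $e_Y$ is already zero in $\mathsf E_{n+1}^{0,0}(Y)$.

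Now take $W=Z$ with the sets $B_i$. Since $\B$ is an $n$-bramble, row $0$ of $\mathsf E_1(Z)$ is the chain complex of a simplex, and rows $1,\ldots,n-1$ vanish. So $e_Z$ is nonzero in $\mathsf E_2^{0,0}(Z)=\mathsf E_{n+1}^{0,0}(Z)$.

It remains to compare the two. Restriction gives a map $f^{-1}\mathcal K_Y\to\mathcal K_T$, and hence a morphism $\mathsf E(Y)\to\mathsf E(T)$. The map $\pi$ is proper with finite fibres, so $\mathsf E(T)$ is also the spectral sequence of $\pi_*\mathcal K_T$. Looking at stalks, we see that $(\pi_*\R_{T_\sigma})^G=\R_{B_\sigma}$. Averaging over $G$ therefore gives a map of complexes $\pi_*\mathcal K_T\to\mathcal K_Z$, and a morphism $\mathsf E(T)\to\mathsf E(Z)$. The composite sends $e_Y$ to $e_Z$, which is impossible on page $n+1$.
\end{proof}

\begin{lemma}\label{hitting}
Let $X$ be an $n$-dimensional variety over $\K$. Let $Z$ be a compact Hausdorff space, $\varphi\colon Z\to X^\bir$ a continuous map, and $\B$ an $n$-bramble in $Z$. Then there is a set $\Sigma\subseteq X^\bir$ with $|\Sigma|\leq\cg(X)$ that meets $\varphi(B)$ for every $B\in\B$.
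\end{lemma}
\begin{proof}
We may take $X$ projective. Let $k:=\cg(X)$, and choose $L_0$ and $S$ as in \eqref{family}. Let $L$ be a finite normal extension of $\K(X)$ containing $L_0$, and put $G:=\operatorname{Aut}(L/\K(X))$. Choose a projective variety $W$ with function field $L$ on which the rational maps to $X$ and to $S\times\PP^1$ are morphisms. Put $Y:=(S\times\PP^1)^\an$ and
\[
T:=\{(z,w)\in Z\times W^\an: w\text{ maps to }\varphi(z)\}.
\]
Then $T$ is compact Hausdorff and has natural maps $\pi\colon T\to Z$ and $f\colon T\to Y$.

Only the generic point of $W$ lies over the generic point of $X$. So the fibre $\pi^{-1}(z)$ is the set of extensions of the absolute value $\varphi(z)$ to $L$. In particular, $G$ acts continuously on $T$. Because $L$ is normal over $\K(X)$, these extensions form a single $G$-orbit. The continuous bijection $T/G\to Z$ is a homeomorphism by compactness.

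By Lemmas~\ref{leray} and~\ref{helly}, some $y\in Y$ lies in $f(\pi^{-1}(B))$ for all $B\in\B$. This $y$ is an absolute value on $\K(S\times\PP^1)$, and it has at most $k$ extensions to $L_0$. Let $\Sigma$ be the set of their restrictions to $\K(X)$. Given $B\in\B$, choose $(z,w)\in T$ with $z\in B$ and $f(z,w)=y$. Then $w|_{L_0}$ extends $y$, so $\varphi(z)=w|_{\K(X)}\in\Sigma$.
\end{proof}

Let $Z$ be a coloured complex. We call a nonempty set $B$ of chambers \emph{solid} if the following holds for every nonempty face $\tau$ of a chamber in $B$: among the chambers of $Z$ containing $\tau$, those outside $B$ carry at most a fraction $\eta$ of the mass. A union of solid sets is solid. We identify a finite set of chambers with their union, which is a coloured complex for the conditional measure.

\begin{lemma}\label{solid}
If $Z$ is an $\varepsilon_n$-product and $B$ is a finite solid set, then $\widetilde H^j(B)=0$ for $0\leq j\leq n-1$.
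\end{lemma}
\begin{proof}
We bound the operator $M_{J,J'}$ of the complex $B$. It vanishes if $J$ or $J'$ is empty, so assume that neither is. Its norm is the supremum of the normalized inner products of two functions $\phi,\psi$ on $B$ that depend on the $J$-face and the $J'$-face respectively, and have mean zero on each $(J\cap J')$-face of $B$.

Extend $\phi$ and $\psi$ to elements of $V_J$ and $V_{J'}$ on $Z$, with value zero on the faces that are not in $B$. Let $\chi:=\one_B$, and take all norms in $Z$. Solidity gives
\[
\|(1-\chi)\phi\|^2\leq\eta\|\phi\|^2,\qquad\|\chi\phi\|^2\geq(1-\eta)\|\phi\|^2.
\]
Since $E_{J\cap J'}(\chi\phi)=0$, we also have $\|E_{J\cap J'}\phi\|\leq\sqrt\eta\,\|\phi\|$. The same holds for $\psi$. From
\[
\langle\chi\phi,\chi\psi\rangle=\langle\phi,M_{J,J'}\psi\rangle+\langle E_{J\cap J'}\phi,E_{J\cap J'}\psi\rangle-\langle(1-\chi)\phi,(1-\chi)\psi\rangle
\]
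we conclude that
\[
|\langle\chi\phi,\chi\psi\rangle|\leq\frac{\varepsilon_n+2\eta}{1-\eta}\,\|\chi\phi\|\,\|\chi\psi\|.
\]
As $\varepsilon_n\leq1/(8n)$, the constant is at most $5/(6n)$. Lemma~\ref{garland} now applies to $B$.
\end{proof}

The last lemma says that a solid set survives the deletion of any small set of chambers. The obvious approach is to keep deleting faces that have lost too many chambers, in the spirit of the fat faces of \cite{KKL,EK}. To control the resulting cascade, we instead solve a fixed point equation.

\begin{lemma}\label{core}
Let $Z$ be an $\varepsilon_n$-product and let $D$ be a set of chambers with $\mu(D)<2\delta_n$. Then there is a solid set of chambers disjoint from $D$.
\end{lemma}
\begin{proof}
Consider the equation
\begin{equation}\label{fixed}
g=\one_D+\theta^{-n-2}\sum_{J,J'\subseteq I}|M_{J,J'}\,g|
\end{equation}
in $L^2(\mu)$. The right-hand side has Lipschitz constant at most $\theta^{-n-2}4^{n+1}\varepsilon_n=\frac12$. So there is a solution $g$, and it satisfies $g\geq\one_D$ and $\|g\|^2\leq4\mu(D)$. Define
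\[
u_J:=\theta^{|J|-n-1}E_Jg\geq0,\qquad B:=\{c: u_J(c)<1\text{ for all }J\subseteq I\}.
\]
Since $u_I=g$, the set $B$ is disjoint from $D$. It is nonempty, because its complement has mass at most
\[
\sum_J\|u_J\|^2\leq2^{n+1}\theta^{-2n-2}\cdot4\mu(D)<1.
\]

Let $c\in B$, and let $\tau$ be its $J$-face for some $J\neq\emptyset$. For $J'\subseteq J$, the function $u_{J'}$ is constant on the chambers containing $\tau$. So any such chamber outside $B$ has $u_{J'}\geq1$ for some $J'\not\subseteq J$. By Markov's inequality, these chambers carry at most a fraction $\sum_{J'\not\subseteq J}(E_Ju_{J'})(c)$ of the mass at $\tau$. Now
\[
E_Ju_{J'}=\theta^{|J'\setminus J|}\,u_{J\cap J'}+\theta^{|J'|-n-1}M_{J,J'}\,g.
\]
At $c$, the first term is at most $\theta$. So is the second, since \eqref{fixed} gives $|M_{J,J'}g|(c)\leq\theta^{n+2}g(c)<\theta^{n+2}$. The fraction is therefore at most $2^{n+1}\cdot2\theta=\eta$, and $B$ is solid.
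\end{proof}

Together, the lemmas give a bound that applies to any variety.

\begin{proposition}\label{general}
Let $X$ be an $n$-dimensional variety over $\K$, let $Z$ be an $\varepsilon_n$-product, and let $\varphi\colon Z\to X^\bir$ be continuous. Suppose that for every $x\in X^\bir$, the chambers whose image contains $x$ have total mass at most $\rho$. Then $\cg(X)\geq\delta_n/\rho$.
\end{proposition}
\begin{proof}
Choose a finite set $Z_0$ of chambers with $\mu(Z_0)>1-\delta_n$, and let $\B$ be the family of solid sets contained in $Z_0$. It is nonempty by Lemma~\ref{core} and closed under unions. By Lemma~\ref{solid} it is an $n$-bramble in the compact space $Z_0$. Let $\Sigma$ be as in Lemma~\ref{hitting}.

Let $D$ consist of the chambers outside $Z_0$ and the chambers whose image meets $\Sigma$. A solid set disjoint from $D$ would be a member of $\B$ whose image misses $\Sigma$. So there is none, and Lemma~\ref{core} gives
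\[
2\delta_n\leq\mu(D)\leq\delta_n+\rho\,|\Sigma|\leq\delta_n+\rho\cdot\cg(X).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Gamma'\subseteq\Gamma$ be the label-preserving subgroup, of index $a$ say, and put $Z:=\Gamma'\backslash\Delta$. Since $q\geq q_n$, Lemma~\ref{product} shows that $Z$ is an $\varepsilon_n$-product. Composing $Z\to\Gamma\backslash\Delta$ with \eqref{embedding} gives a continuous map $Z\to X_\Gamma^\bir$ whose fibres have at most $a$ points. By the second statement of Lemma~\ref{product}, Proposition~\ref{general} applies with
\[
\rho=\frac{a(n+1)}{\vol(\Gamma')}=\frac{n+1}{\vol(\Gamma)}.\qedhere
\]
\end{proof}

\section{Examples}
In the following towers, Theorem~\ref{main} and \eqref{upper} determine both invariants up to a constant factor.

\begin{example}[Compact ball quotients]
Let $p\geq q_n$ be prime, and let $\Gamma_0\subset\PGL_{n+1}(\Q_p)$ be a torsion-free cocompact lattice. Such lattices exist by \cite{BH} and Selberg's lemma. The variety $X_{\Gamma_0}$ is smooth and projective, its canonical bundle is ample, and its Chern numbers are proportional to those of $\PP^n$ \cite{Mus,Kur}. Fix a field isomorphism $\K\cong\C$. As in Mumford's construction \cite{Mum}, Yau's theorem \cite{Yau} shows that $X_{\Gamma_0}$ becomes a quotient of the complex $n$-ball.

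A subgroup $\Gamma\subseteq\Gamma_0$ of index $N$ gives an \'etale cover of degree $N$, and
\[
c_n\vol(\Gamma_0)\cdot N\leq\cg(X_\Gamma)\leq\irr(X_\Gamma)\leq\irr(X_{\Gamma_0})\cdot N.
\]
Since $\Gamma_0$ is residually finite, $N$ is unbounded. So in every dimension there is an infinite tower of compact ball quotients $X$ whose covering gonality is comparable to the canonical volume $K_X^n$. Examples are the towers, with level prime to $p$, of the unitary Shimura varieties that admit such a $p$-adic uniformization \cite{Var}.
\end{example}

\begin{example}[Drinfeld modular varieties]
Let $A:=\F_q[t]$ with $q\geq q_n$, let $F:=\F_q((1/t))$, and let $\Gamma_0$ be the image of $\GL_{n+1}(A)$ in $\PGL_{n+1}(F)$. Then $X_{\Gamma_0}$ is the coarse moduli space of Drinfeld modules of rank $n+1$. It is an open subset of a weighted projective space, hence rational. For every congruence subgroup $\Gamma\subseteq\Gamma_0$ of index $N$ we get
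\[
c_n\vol(\Gamma_0)\cdot N\leq\cg(X_\Gamma)\leq\irr(X_\Gamma)\leq N.
\]
For instance, the moduli space of Drinfeld modules of rank $n+1$ with a point of prime order $\mathfrak p$ has $N=(|A/\mathfrak p|^{n+1}-1)/(q-1)$. Over other global function fields, Theorem~\ref{main} applies as soon as the residue field at $\infty$ has at least $q_n$ elements. This extends the linear bound of \cite{CKK} from rank two to all ranks.
\end{example}

We have not tried to optimize $q_n$, which is $2^{O(n^2)}$, and we are not able to remove the hypothesis $q\geq q_n$. Thus the covers of Mumford's fake projective plane, where $q=2$, remain open. The method also says nothing about ball quotients that have no non-archimedean uniformization.

\section{Complete intersections}
Problem 4.1 of \cite{BDELU} asks for bounds on the irrationality invariants of a complete intersection that are multiplicative in the degrees $d_1,\ldots,d_r$. Chen, Church and Zhao \cite{CCZ} solved it for large degrees: for general $X$ with all $d_i\geq n$, they prove
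\[
\cg(X)\geq\bigl(d_1-2(n+1)\sqrt{d_1}\bigr)(d_2-n+1)\cdots(d_r-n+1)+1.
\]
This is asymptotically sharp for fixed $r$, but it gives nothing when all degrees are at most $4(n+1)^2$. The following bound is weaker for large degrees and fixed $r$, but it has no restriction on the degrees. For $r$ quadrics it is exponential in $r$, where the positivity of the canonical bundle used in \cite{BDELU} gives $r-n+1$.

\begin{theorem}
Let $X\subset\PP^{n+r}_\C$ be a very general complete intersection of degrees $d_1,\ldots,d_r$. Then
\[
\cg(X)\geq\delta_n\binom{n+r}{n}^{-1}d_1\cdots d_r.
\]
\end{theorem}
\begin{proof}
Let $\K$ be the completed algebraic closure of $\C((t))$. Choose linear forms $\ell_{ij}$ for $j\in[d_i]:=\{1,\ldots,d_i\}$ and forms $G_i$ of degree $d_i$, whose coefficients are complex numbers that are algebraically independent over $\Q$. The equations
\[
\ell_{i1}\cdots\ell_{id_i}=tG_i\qquad(i=1,\ldots,r)
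\]
again have algebraically independent coefficients. A suitable field isomorphism $\C\cong\K$ carries the very general $X$ to the variety they define, so we may work with the latter.

The same equations define a model over the valuation ring. Consider its open part where all $G_i$ are invertible. At a point of the special fibre, put $A_i:=\{j:\ell_{ij}=0\}$. Near this point, the equations take the form $\prod_{j\in A_i}x_{ij}=t$, where the $x_{ij}$ are part of a system of \'etale coordinates. So this open part is strictly polystable. It has one stratum, a dense open subset of a linear space, for each tuple of nonempty sets $A_i\subseteq[d_i]$ with $\sum_i(|A_i|-1)\leq n$.

By \cite[\S5]{Ber99}, the cell complex dual to the strata embeds in $X^\an$ as a skeleton, which consists of monomial points. These have $d(x)=n$, so they lie in $X^\bir$. In our case the dual complex is the $n$-skeleton $P$ of a product of simplices. Its points are the tuples $(\nu_1,\ldots,\nu_r)$ of probability distributions on $[d_1],\ldots,[d_r]$ with $\sum_i(|\operatorname{supp}\nu_i|-1)\leq n$.

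Let $V:=[d_1]\times\cdots\times[d_r]$, and let $Z$ be the join of $n+1$ copies of $V$, with the uniform measure on its set of chambers $V^{n+1}$. It is a $0$-product. Consider the point with barycentric coordinates $(s_0,\ldots,s_n)$ in the chamber $(v_0,\ldots,v_n)$. Let $\gamma\colon[0,1]\to V$ take the values $v_0,\ldots,v_n$ on consecutive intervals of lengths $s_0,\ldots,s_n$. Let $\nu_i$ be the distribution of the $i$th coordinate of $\gamma(s)$, for $s$ uniform in $[(i-1)/r,\,i/r]$. Since $\gamma$ has at most $n$ jumps, this defines a continuous map $\varphi\colon Z\to P$.

Fix $\nu\in P$, and choose $w\in V$ with $w_i\in\operatorname{supp}\nu_i$ for all $i$. If the image of the chamber $(v_0,\ldots,v_n)$ contains $\nu$, then there is a nondecreasing map $j\colon[r]\to I$ with $(v_{j(i)})_i=w_i$ for all $i$. There are $\binom{n+r}{n}$ such maps, and each accounts for a set of chambers of mass $1/(d_1\cdots d_r)$. Proposition~\ref{general} completes the proof.
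\end{proof}

\section{Topological overlap}
Gromov \cite{Gro} calls attention to $n$-dimensional complexes for which every continuous map to $\R^n$ has a point covered by a fixed fraction of the $n$-simplices. For finite quotients of $\Delta$ with $q$ large, Fox, Gromov, Lafforgue, Naor and Pach \cite{FGLNP} proved this for maps that are affine on simplices. For continuous maps, Kaufman, Kazhdan and Lubotzky \cite{KKL} and Evra and Kaufman \cite{EK} proved it for the $n$-skeleta of quotients of $(n+1)$-dimensional buildings; see also the survey \cite{Lub}. Their route, through cosystolic expansion over $\F_2$, needs the extra dimension. To our knowledge, the case of the $n$-dimensional quotients themselves has remained open. It follows from the lemmas of Section 2.

\begin{theorem}\label{overlap}
Let $Z$ be a finite $\varepsilon_n$-product, and let $f$ be a continuous map from $Z$ to an $n$-Leray space. Then there is a point $y$ such that the chambers whose image contains $y$ have total mass at least $2\delta_n$.
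\end{theorem}
\begin{proof}
The solid sets of $Z$ form an $n$-bramble by Lemma~\ref{solid}. By Lemma~\ref{helly} with the trivial group, their images have a common point $y$. Every solid set thus contains a chamber whose image contains $y$, and Lemma~\ref{core} gives the bound.
\end{proof}

\begin{corollary}
Let $q\geq q_n$ and let $\Gamma\subset\PGL_{n+1}(F)$ be a torsion-free cocompact lattice. For every continuous map $\Gamma\backslash\Delta\to\R^n$, some point lies in the images of at least a fraction $2\delta_n$ of the $n$-simplices. In particular, this holds for the Ramanujan complexes that are quotients of $\Delta$ by such lattices.
\end{corollary}
\begin{proof}
The image lies in a closed ball, which is $n$-Leray. Let $\Gamma'$ be the label-preserving subgroup. The measure on $\Gamma'\backslash\Delta$ is uniform, and each $n$-simplex of $\Gamma\backslash\Delta$ has the same number of lifts to it. Apply Lemma~\ref{product} and Theorem~\ref{overlap} to $\Gamma'\backslash\Delta$.
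\end{proof}

\end{document}
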